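\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{const}[thm]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\A{\mathbb A}
\def\Cp{\mathbb C_p}
\def\O{\mathcal O}
\def\E{\mathcal E}
\def\F{\mathcal F}
\def\Y{\mathcal Y}
\def\X{\mathsf X}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\HN}{HN}
\DeclareMathOperator{\Newt}{Newt}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}
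\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\begin{document}
\setcounter{tocdepth}{1}
\title[Newton strata and incidences with algebraic varieties]{Newton strata, Harder-Narasimhan strata and incidences with algebraic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A point of a $p$-adic Grassmannian defines a finitely generated $\Z_p$-submodule $T$ of $C^d$. For an algebraic subvariety $Z$ of any codimension we bound the volume of the part of $T$ that is close to $Z$, and of the part that is close to $T\cap Z$. Both bounds are linear in the degree of $Z$ and sharp up to a constant factor. The exponents in the first bound form the Newton polygon of the point, and those in the second form its Harder-Narasimhan polygon. We deduce a description without period rings of the admissible locus for isoclinic $p$-divisible groups, and a sharp $p$-adic Schwarz lemma in several variables.
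\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be a prime and let $C$ be a complete algebraically closed extension of $\Q_p$. We fix integers $1\leq d\leq h$ and the minuscule cocharacter $\mu=(1^{(d)},0^{(h-d)})$ of $\GL_h$. The Schubert cell $\Gr_\mu$ in the $B^+_{\rm dR}$-Grassmannian is then the Grassmannian of $d$-dimensional subspaces of $C^h$. Every $x\in\Gr_\mu(C)$ defines a modification $\E_x$ of the trivial bundle of rank $h$ on the Fargues-Fontaine curve.

Two polygons are attached to $x$. The Newton polygon records the slopes of $\E_x$, and the admissible locus is the set of points where it is a straight line. The Harder-Narasimhan polygon of Dat-Orlik-Rapoport \cite{DOR}, Fargues \cite{Far} and Nguyen-Viehmann \cite{NV} only tests the subbundles that come from subspaces of $\Q_p^h$. It is a straight line on the weakly admissible locus. The two polygons agree at classical points \cite[Prop.~5.5]{NV}, which is a form of the theorem of Colmez and Fontaine \cite{CF}, but they differ in general.

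The second polygon is defined by linear algebra, whereas the first is defined through period rings. The problem of describing the admissible locus goes back to Grothendieck \cite{Gro}, who asked which filtrations on an isocrystal come from $p$-divisible groups. Rapoport and Zink \cite{RZ} recast it as the problem of determining the image of their period map. The answers of Hartl \cite{Har}, Faltings \cite{Fal} and Scholze-Weinstein \cite{SW} are given in terms of the Robba ring, the crystalline period ring, and the Fargues-Fontaine curve, respectively.

In this article we show that both polygons are the answers to elementary questions on the position of a compact group in affine space. Write $x$ as the column span of an $h\times d$ matrix, and let $T\subset C^d$ be the $\Z_p$-module generated by its rows. We denote by $\vol$ the Haar measure of total mass $1$ on $T$. For $1\leq k\leq d$ let $\alpha_k$, resp.~$\beta_k$, be the abscissa at which the Newton polygon, resp.~the Harder-Narasimhan polygon, reaches the height $k$. These numbers determine the polygons. Our main results, Theorems \ref{thmnewt} and \ref{thmhn}, state that for all $n\geq 0$ and every algebraic subvariety $Z\subset C^d$ of pure codimension $k$,
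\begin{align}
\vol\big(T\cap(Z+p^n\O_C^d)\big)&\leq c\cdot\deg Z\cdot p^{-n\alpha_k},\label{introN}\\
\vol\big((T\cap Z)+p^nT\big)&\leq c\cdot\deg Z\cdot p^{-n\beta_k},\label{introH}
\end{align}
where $c$ depends only on $T$. Both bounds are sharp: for every $n$ there is a $Z$ for which the left hand side is $1$ and the right hand side is bounded independently of $n$.

Thus the difference between the two stratifications is the difference between passing close to points of $T$ and passing through them. In particular, $x$ is admissible if and only if a hypersurface that comes within $p^{-n}$ of every point of $T$ must have degree at least a constant times $p^{nh/d}$. It is weakly admissible if and only if the same lower bound holds for hypersurfaces that meet every coset of $p^nT$ in $T$. Here $p^{nh/d}$ is the order of the degree that interpolation through $p^{nh}$ arbitrary points provides.

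Let us comment on related work. For $T=\Z_p^d$, estimates of the type \eqref{introH} go back to Serre and Oesterl\'e, see \cite{Oes}, and \eqref{introN} is an analogue of Wongkew's bound for tubes around real varieties \cite{Won}. In that case $\alpha_k=\beta_k=k$. The number $\beta_1$ is the analogue for $\Z_p$-modules of Waldschmidt's generalized Dirichlet exponent \cite{Wal}. It is familiar from zero estimates such as \cite{Phi} that subgroups control exact vanishing, and our successive cutting by hypersurfaces follows the pattern of those arguments. A different kind of intersection, of analytic varieties with Banach-Colmez spaces, is studied by Howe and Li \cite{HL}.

The hypersurfaces that we use are built from the coefficients of the series $\exp\langle z,\log_G\X\rangle$, where $G$ is the $p$-divisible group attached to $x$ by Scholze and Weinstein. These coefficients are polynomials in $z$ with integral values on $T$. They are basic objects of $p$-adic Fourier theory, see Katz \cite{Kat}, Schneider-Teitelbaum \cite{ST} and Graham-van Hoften-Howe \cite{GHH}. Our main step, Proposition \ref{propcut}, shows that after restriction to the part of $G$ with the largest slopes they cannot all remain integral along a subvariety of large dimension. If they did, a variant of Dwork's lemma \cite{Dwo} would continue too many exponential functions to one affinoid curve. This proves \eqref{introN}. We deduce \eqref{introH} from it by moving $x$ close to a classical point with a discontinuous field embedding.

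In Theorem \ref{thmadm} we show that admissibility can always be certified at a single value of $n$. This exhibits the admissible locus as the union of a computable sequence of sets defined by polynomial inequalities over $\Z$. In Corollary \ref{corrz} we transfer the criterion to the Rapoport-Zink period domain of any isoclinic $p$-divisible group. Finally, Theorem \ref{thmschwarz} is a Schwarz lemma for $T$ with the optimal exponent. For products such as $\O_K^d$ with $K|\Q_p$ finite, results of this kind are due to Serre \cite{Ser}, Robba \cite{Rob} and Roy \cite{Roy}. We do not treat non-minuscule cocharacters, nor modifications of bundles that are not semi-stable.

\section*{Notation}
\begin{itemize}
\item The valuation and absolute value of $C$ satisfy $v(p)=1$ and $|p|=p^{-1}$. The residue field is $\kappa$. On $C^d$ we use the maximum norm $\|\cdot\|$, and $B_n=p^n\O_C^d$.
\item $X$ is the Fargues-Fontaine curve for $\Q_p$ and $C^\flat$, and $i:\{\infty\}\to X$ is the point defined by $C$. By \cite{FF}, every vector bundle on $X$ is a direct sum of stable bundles $\O(\lambda)$, and its $H^1$ vanishes if and only if all slopes are non-negative.
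\item Polygons are concave functions on $[0,h]$ starting at the origin, and are ordered pointwise.
\item A subvariety of $C^d$ is a reduced closed subscheme of $\A^d_C$, which we identify with its set of $C$-points. If it is of pure dimension, its degree is the sum of the degrees of the projective closures of its irreducible components.
\item Results of \cite{NV} and \cite{Vie} are cited with the numbering of the preprint versions.
\end{itemize}

\section{Compact subgroups and modifications of the trivial bundle}

\subsection{The two polygons}\label{secpoly}

Let $\xi$ be a uniformizer of $B^+_{\rm dR}$. A point $x\in\Gr_\mu(C)$ is a lattice between $(B^+_{\rm dR})^h$ and $\xi^{-1}(B^+_{\rm dR})^h$, and corresponds to a subspace $W\subseteq C^h$ of dimension $d$. The bundle $\E_x\supset\O^h$ has degree $d$, and its dual is given by
\begin{equation}\label{eqdual}
\E_x^\vee=\ker\big((\Q_p^h)^\vee\otimes\O\longrightarrow i_*W^\vee\big).
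\end{equation}
We write $\Newt(x)$ for the polygon of the slopes of $\E_x$, which is denoted $\Newt(\E_x)^*$ in \cite{NV}. For a subspace $U\subseteq\Q_p^h$, the saturation of $U\otimes\O$ in $\E_x$ has degree $\deg U:=\dim(W\cap U_C)$. The polygon $\HN(x)$ is the concave envelope of the points $(\dim U,\deg U)$. Both polygons have slopes in $[0,1]$ and integral break points, they end in $(h,d)$, and $\HN(x)\leq\Newt(x)$.

\begin{definition}
\begin{enumerate}
\item For $0\leq k\leq d$ let $\alpha_k=\alpha_k(x)$, resp.~$\beta_k=\beta_k(x)$, be the smallest number at which $\Newt(x)$, resp.~$\HN(x)$, takes the value $k$.
\item Let $T=T_x$ be the image of $(\Z_p^h)^\vee$ in $W^\vee$.
\end{enumerate}
\end{definition}

Thus $x$ is admissible if and only if $\alpha_1=h/d$, and weakly admissible if and only if $\beta_1=h/d$. A basis of $W$ identifies $W^\vee$ with $C^d$. If we write it as the columns of a matrix, then $T$ is generated by the rows $\gamma_1,\dotsc,\gamma_h$. Every finitely generated $\Z_p$-submodule that spans $C^d$ arises in this way.

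Let $U\subseteq\Q_p^h$ be the smallest subspace with $W\subseteq U_C$. Replacing $\Q_p^h$ by $U$ does not change $T$, and removes a final horizontal segment from both polygons. Hence it does not change the $\alpha_k$ and $\beta_k$. \emph{In all proofs about these numbers we may and will assume that the $\gamma_i$ are linearly independent over $\Q_p$.} Then $T$ has rank $h$ and all slopes of $\HN(x)$ are positive.

\begin{lemma}\label{lemflag}
There are $C$-subspaces $C^d=L_0\supsetneq L_1\supsetneq\dotsb\supsetneq L_r=0$ such that the vertices of $\HN(x)$ are the points $(\rk T/(T\cap L_i),\codim L_i)$. Moreover,
\[
\beta_1=\min_{L\subsetneq C^d}\frac{\rk T/(T\cap L)}{\codim L}.
\]
\end{lemma}
\begin{proof}
Let $V=T\otimes\Q_p=(\Q_p^h)^\vee$. For $U\subseteq\Q_p^h$, the $C$-span $L_U$ of $U^\perp\subseteq V$ in $W^\vee$ is the annihilator of $W\cap U_C$, so $\codim L_U=\deg U$. Conversely, for any $L$ the space $U_L=(V\cap L)^\perp$ has dimension $\rk T/(T\cap L)$ and degree at least $\codim L$. Hence $\beta_1$ is at most the minimum in the lemma. Let $U$ be a step of the Harder-Narasimhan filtration. Then $U_{L_U}\subseteq U$ has degree at least $\deg U$. As $\HN(x)$ is strictly increasing, $U_{L_U}=U$. So the spaces $L_U$ form the required chain, and $L_1$ attains the minimum.
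\end{proof}

\subsection{The associated formal group}\label{secformal}

We fix an isomorphism $\Z_p(1)\cong\Z_p$. By \cite[Thm.~B]{SW} there is a $p$-divisible group $G$ over $\O_C$ with Tate module $\Z_p^h$ and Hodge-Tate filtration $\Lie G\otimes C=W$. An element $t\in T=(\Z_p^h)^\vee$ is a homomorphism $G\to\mu_{p^\infty}$ whose differential is the linear form $t$ on $W$. Since $T\to W^\vee$ is injective, $G$ is connected. We use the following further results, see \cite[Thm.~A, Thm.~5.1.4, Prop.~5.1.6]{SW} and \cite[Thm.~14.1.1]{SW2}.
\begin{enumerate}
\item[(a)] There is an additive functor $H\mapsto\E(H)$ from $p$-divisible groups over $\O_C/p$ up to isogeny to vector bundles on $X$, with $H^0(\E(H))=\tilde H(\O_C/p):=\varprojlim_pH(\O_C/p)$. It maps the base change of a simple group over $\overline{\mathbb F}_p$ of dimension $a$ and height $b$ to $\O(a/b)$.
\item[(b)] We have $\E(G)\cong\E_x$, and there is an exact sequence
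\[
0\longrightarrow\O^h\longrightarrow\E(G)\longrightarrow i_*W\longrightarrow0.
\]
The induced map $\tilde G(\O_C/p)=\tilde G(\O_C)\to W$ is the projection to $G(\O_C)$ followed by $\log_G$.
\item[(c)] $G\otimes\O_C/p$ is isogenous to the base change of a $p$-divisible group over $\overline{\mathbb F}_p$.
\end{enumerate}

Choose coordinates $\X=(\X_1,\dotsc,\X_d)$ on the formal group $G$. They identify $W$ and $W^\vee$ with $C^d$, and we denote the pairing by $\langle\ ,\ \rangle$. In these coordinates $T\subset B_0$. The power series defining the homomorphism $t\in T$ is
\begin{equation}\label{eqchar}
\exp\langle t,\log_G\X\rangle\in1+(\X)\,\O_C[\![\X]\!].
\end{equation}
The partial derivatives of $\log_G$ have integral coefficients, so its terms of degree $r$ have coefficients in $\frac1r\O_C$. Hence a point whose coordinates are divisible by $p$ has a logarithm divisible by $p$. It follows that two points of $G$ that are congruent modulo $p$ have logarithms that are congruent modulo $p$. This holds for points with values in $\O_C$, and for points given by integral power series without constant term.

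For coprime integers $0<a\leq b$ there is a formal group over $\mathbb F_p$ of dimension $a$ and height $b$ on which $[p^a]$ is the $b$-th power of Frobenius. By (c) and the Dieudonn\'e-Manin classification there is a product $H$ of such groups and an isogeny $\rho:H\otimes\O_C/p\to G\otimes\O_C/p$. We order the factors by decreasing $a/b$, and number their coordinates $Y_1,\dotsc,Y_d$ accordingly. Put $\theta_i=b/a$ for the factor to which $Y_i$ belongs. By (a) and (b),
\begin{equation}\label{eqtheta}
1\leq\theta_1\leq\dotsb\leq\theta_d,\qquad\alpha_k=\theta_1+\dotsb+\theta_k,\qquad\alpha_d=h.
\end{equation}
Let $m_0$ be a common multiple of the dimensions of the factors. Then on $H$ we have
\begin{equation}\label{eqmult}
[p^m](Y)=\big(Y_1^{p^{m\theta_1}},\dotsc,Y_d^{p^{m\theta_d}}\big)\qquad\text{for all }m\in m_0\N.
\end{equation}
We put $q=p^{m_0}$ and $q_i=p^{m_0\theta_i}\geq q$.

\begin{const}\label{constell}
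Fix $j\in\{1,\dotsc,d\}$. Let $H'$ be the product of the factors of $H$ up to and including the one containing $Y_j$. Let $e\geq j$ be its dimension, so that $\theta_e=\theta_j$. Lift $\rho|_{H'}$ to a tuple $\sigma\in\O_C[\![Y_1,\dotsc,Y_e]\!]^d$ without constant term, and put $\ell=\log_G\circ\,\sigma$. Since $\sigma$ is a homomorphism modulo $p$, we have
\begin{equation}\label{eqfrob}
\ell(Y_1^{q_1},\dotsc,Y_e^{q_e})-q\,\ell(Y)\in p\,\O_C[\![Y]\!]^d.
\end{equation}
For $m\in m_0\N$ consider the closed polydisc
\[
\Pi_m=\{y\in C^e\mid v(y_i)\geq p^{-m\theta_i}\text{ for all }i\}.
\]
By \eqref{eqmult} it consists of the lifts of the points of $H'(\O_C/p)$ that are killed by $p^m$. Thus $[p^m]\sigma(y)\equiv0\pmod p$ for $y\in\Pi_m$, and
\begin{equation}\label{eqgrowth}
\|\ell(y)\|\leq p^m\qquad\text{for all }y\in\Pi_m.
\end{equation}
\end{const}

The next lemma says that after a suitable projection, $\ell(\Pi_m)$ is as large as \eqref{eqgrowth} allows.

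\begin{lemma}\label{lemL}
There are a subspace $L\subseteq C^d$ of dimension $e$ and an integer $a_0\geq0$ with the following property. For every $m\in m_0\N$ and every linear form $\varphi$ on $L$ of norm at most $p^{m-a_0}$, there is a $y\in\Pi_m$ such that $\varphi-\langle\,\cdot\,,\ell(y)\rangle|_L$ has norm at most $1$.
\end{lemma}
\begin{proof}
The bundle $\F_0=\E(H')$ is a direct summand of $\E(G)$ of degree $e$, with positive slopes. We construct $z_1,\dotsc,z_e\in W^\vee$ such that for $r\leq e$ the kernel $\F_r$ of the map $\F_0\to i_*W\to i_*C^r$ given by $z_1,\dotsc,z_r$ has degree $e-r$ and satisfies $H^1(\F_r)=0$.

Assume that $\F_r$ is constructed and $r<e$. Its slopes are non-negative and its degree is positive, so its summand $\F^+$ of positive slopes is non-zero. As $\Hom(\F^+,\O^h)=0$, the map $\F^+\to i_*W$ is non-zero. Choose $z_{r+1}$ such that the induced map $\F^+\to i_*C$ is surjective. Its kernel $\mathcal K$ has non-negative slopes. Indeed, a quotient bundle $\mathcal K/\mathcal K'$ of negative degree would give a quotient $\F^+/\mathcal K'$ of positive rank and degree at most $0$. Thus $H^1(\mathcal K)=0$, so $H^0(\F_r)\to C$ is surjective. This implies $H^1(\F_{r+1})=0$ and $\deg\F_{r+1}=e-r-1$.

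It follows that $H^0(\F_0)\to C^e$ is surjective. In particular, the $z_r$ span a subspace $L$ of dimension $e$, and we obtain a $\Q_p$-linear surjection
\[
\lambda:\tilde H'(\O_C/p)\longrightarrow L^\vee.
\]
By (b) it maps $\bar y=(\bar y_0,\bar y_1,\dotsc)$ to $\langle\,\cdot\,,\log_Gg\rangle|_L$ for a certain lift $g\in G(\O_C)$ of $\rho(\bar y_0)$. If $y$ is any lift of $\bar y_0$, then $g\equiv\sigma(y)\pmod p$. So $\lambda(\bar y)-\langle\,\cdot\,,\ell(y)\rangle|_L$ has norm at most $1$.

Let $\Omega$ be the subgroup defined by $\bar y_0=0$. Since $H'(\O_C/p)$ is a $p$-power torsion group, $L^\vee=\bigcup_mp^{-m}\lambda(\Omega)$. By Baire's theorem, the closure of the subgroup $\lambda(\Omega)$ contains the ball of radius $p^{-a_0}$ for some $a_0\geq0$. For $\varphi$ as in the lemma we can therefore find $\bar y\in p^{-m}\Omega$ with $\|\varphi-\lambda(\bar y)\|\leq1$. Any lift $y$ of $\bar y_0$ lies in $\Pi_m$ and has the required property.
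\end{proof}

\section{Newton strata and volumes of tubes}

\begin{thm}\label{thmnewt}
Let $x\in\Gr_\mu(C)$ and $T=T_x\subset C^d$. There is a constant $c$ such that the following holds for all $1\leq k\leq d$ and all $n\geq0$.
\begin{enumerate}
\item For every subvariety $Z\subset C^d$ of pure codimension $k$,
\[
\vol\big(T\cap(Z+B_n)\big)\leq c\cdot\deg Z\cdot p^{-n\alpha_k}.
\]
\item There is a subvariety $Z$ of pure codimension $k$ with $\deg Z\leq c\,p^{n\alpha_k}$ and $T\subset Z+B_n$.
\end{enumerate}
\end{thm}

A linear change of coordinates only affects $c$, so we work with the coordinates of Section \ref{secformal}. Both assertions follow from the next proposition, which increases the codimension by one. Its proof uses three lemmas on affinoid curves that are proved in the appendix.

\begin{prop}\label{propcut}
There are a constant $c$ and an integer $n_0\geq0$ with the following property. Let $1\leq j\leq d$ and $n\geq n_0+2$. Let $Z\subseteq C^d$ be a subvariety of pure codimension $j-1$, and let $S$ be a finite subset of $Z\cap(T+B_n)$. Then there is a polynomial $P$ of degree at most $c\,p^{n\theta_j}$ that vanishes on no irreducible component of $Z$, and such that
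\[
S\subset\big(Z\cap\{P=0\}\big)+B_{n-n_0}.
\]
\end{prop}
\begin{proof}
It is enough to find $c$ and $n_0$ for each $j$ separately. We use the notation of Construction \ref{constell} and Lemma \ref{lemL}, and put $n_0=a_0+2m_0+3$. Let $m$ be the largest multiple of $m_0$ with $m+m_0\leq n-2$. Put
\[
\eta=p^{a_0+1-m},\qquad s=\tfrac12p^{-m\theta_j},\qquad D=(m_0+2)/s.
\]
Then $\eta\leq p^{n_0-n}\leq p^{-2}$, and $D$ is an integer with $D\leq2(m_0+2)p^{n\theta_j}$.

Choose $\varpi_i\in C$ of valuation $p^{-(m+m_0)\theta_i}$ for $i\leq e$. For $z\in C^d$ consider the power series
\[
f_z(U)=\langle z,\ell(\varpi_1U_1,\dotsc,\varpi_eU_e)\rangle,\qquad\exp f_z(U)=\sum_{I\in\N^e}Q_I(z)U^I.
\]
Each $Q_I$ is a polynomial in $z$ of degree at most $|I|$. For $t\in T$, the series $\exp f_t$ has integral coefficients by \eqref{eqchar}. For $z\in B_n$, the estimate \eqref{eqgrowth} on $\Pi_{m+m_0}$ shows that $f_z$ has coefficients in $p^2\O_C$, so $\exp f_z$ is integral as well. Since $f_z$ is additive in $z$, we obtain
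\begin{equation}\label{eqint}
|Q_I(z)|\leq1\qquad\text{for all $I$ and all }z\in T+B_n.
\end{equation}

Let $z_0\in S$. The intersection $Z\cap(z_0+L)$ has dimension at least $e-(j-1)\geq1$ at $z_0$, so it contains a curve through $z_0$. Let $\Gamma$ be the affinoid part of this curve defined by $\|z-z_0\|\leq\eta$. The reduction of $\Gamma$ maps finitely onto a curve in the reduction $\A^e_\kappa$ of the corresponding ball in $z_0+L$. A general linear form is finite on that curve. By \cite[6.3.5, Thm.~1]{BGR} there is thus a linear form $u$ on $L$ of norm $1$ such that $z\mapsto u(z-z_0)$ is a finite map from $\Gamma$ to the closed disc of radius $\eta$. We denote this map again by $u$. Let $\Y=\Y(z_0)$ be a connected component of the normalization of $\Gamma$ that has a point above $z_0$.

\emph{Claim.} Some $Q_I$ with $|I|\leq D$ takes a value of absolute value greater than $1$ on $\Y$.

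Assume the contrary. We apply Lemma \ref{lemdwork} to $A=\O(\Y)$, to $f=f_z$ where $z\in(A^\circ)^d$ is the tautological point, and to $\psi_i(U)=\varpi_i^{q_i-1}U_i^{q_i}$. The required congruence is \eqref{eqfrob}. For $y\in\Pi_m$ and $i\leq e$ we have
\[
v(y_i/\varpi_i)\geq p^{-m\theta_i}(1-q_i^{-1})\geq s.
\]
The lemma thus provides a unit $E_y\in A$ with $\log E_y=\langle z,\ell(y)\rangle$.

Now let $a\in C$ with $|a|\leq p/\eta=p^{m-a_0}$. By Lemma \ref{lemL} there is a $y\in\Pi_m$ such that $\varphi=au-\langle\,\cdot\,,\ell(y)\rangle|_L$ has norm at most $1$. As $\eta\leq p^{-2}$, the function $E=E_y\cdot\exp\varphi(z-z_0)$ is a well-defined unit of $A$. It satisfies $dE=aE\,du$. So this equation has a non-zero solution for every $a$ in a disc of radius $p/\eta$. This contradicts Lemma \ref{lemexp}, and proves the claim.

For each $z_0\in S$ choose a point of $\Y(z_0)$ at which $\max_{|I|\leq D}|Q_I|>1$. Let $P_0=\sum_{|I|\leq D}c_IQ_I$ with $c_I\in\O_C$. If the reduction of $(c_I)$ avoids finitely many hyperplanes, then $|P_0|>1$ at all chosen points. On the other hand, $|P_0(z_0)|\leq1$ by \eqref{eqint}. By Lemma \ref{lemvalues}, all $a\in\O_C$ outside finitely many residue classes are values of $P_0$ on each $\Y(z_0)$. We choose such an $a$ for which $P_0-a$ vanishes on no component of $Z$, and take $P=P_0-a$.
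\end{proof}

\begin{proof}[Proof of Theorem \ref{thmnewt}]
In the situation of the proposition, with $S\neq\emptyset$, the variety $Z'=Z\cap\{P=0\}$ has pure codimension $j$, and $\deg Z'\leq c\,p^{n\theta_j}\deg Z$ by B\'ezout's inequality. Moving each point of $S$ by an element of $B_{n-n_0}$, we obtain a finite subset of $Z'\cap(T+B_{n-n_0})$. So the proposition can be applied again, with $j+1$ and $n-n_0$ in place of $j$ and $n$. Below, $c'$ and $c''$ denote constants depending only on $T$.

For (2), let $N=n+kn_0+2$. We start with $C^d$, with a set of representatives of $T/p^NT$ and with the parameter $N$, and apply the proposition for $j=1,\dotsc,k$. The resulting variety $Z$ satisfies $T\subset Z+B_n$. By \eqref{eqtheta}, its degree is at most $c'p^{n\alpha_k}$.

For (1), we may assume that $T_Z=T\cap(Z+B_n)$ is non-empty and that $n\geq dn_0+2$, because the volume is at most $1$. The set $T_Z$ is a union of cosets of $p^nT$. Choose a finite set $S\subset Z\cap(T+B_n)$ with $T_Z\subset S+B_n$, and apply the proposition for $j=k+1,\dotsc,d$. We obtain a finite set $Z_d$ with $T_Z\subset Z_d+B_{n-dn_0}$ and
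\[
\#Z_d\leq c'\deg Z\cdot p^{n(\theta_{k+1}+\dotsb+\theta_d)}=c'\deg Z\cdot p^{n(h-\alpha_k)}.
\]
All norms on the $h$-dimensional $\Q_p$-vector space $T\otimes\Q_p$ are equivalent. Hence a translate of $B_{n-dn_0}$ meets $T$ in a set of volume at most $c''p^{-nh}$. This proves (1).
\end{proof}

\begin{remark}
Let $\delta_k(n)$ be the least degree of a subvariety $Z$ of pure codimension $k$ with $T\subset Z+B_n$. By the theorem, $\alpha_k=\lim_{n\to\infty}\frac1n\log_p\delta_k(n)$. So the Newton strata of $\Gr_\mu$ are the level sets of these limits. Conversely, the classification of vector bundles on $X$ shows that the limits are rational numbers with denominator at most $d$, and that they form a convex function of $k$.
\end{remark}

\section{Harder-Narasimhan strata and exact incidences}

\begin{thm}\label{thmhn}
Let $x\in\Gr_\mu(C)$ and $T=T_x\subset C^d$. There is a constant $c$ such that the following holds for all $1\leq k\leq d$ and all $n\geq0$.
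\begin{enumerate}
\item For every subvariety $Z\subset C^d$ of pure codimension $k$,
\[
\vol\big((T\cap Z)+p^nT\big)\leq c\cdot\deg Z\cdot p^{-n\beta_k}.
\]
\item There is a subvariety $Z$ of pure codimension $k$ with $\deg Z\leq c\,p^{n\beta_k}$ that meets every coset of $p^nT$ in $T$.
\end{enumerate}
\end{thm}

This statement does not involve the absolute value of $C$, and we use the freedom to change it. Let $K\subset C$ be the field generated over $\Q_p$ by the coordinates of the $\gamma_i$. Every $\Q_p$-embedding $\iota:K\to\Cp$, continuous or not, defines a point $\iota x\in\Gr_\mu(\Cp)$. The numbers $\dim(W\cap U_C)$ are computed by ranks of matrices over $K$, so $\HN(\iota x)=\HN(x)$.

\begin{lemma}\label{lememb}
There is a $\Q_p$-embedding $\iota:K\to\Cp$ with $\Newt(\iota x)=\HN(x)$.
\end{lemma}
\begin{proof}
Choose an integral affine $\Q_p$-variety $M$ with function field $K$, on which the matrix $(\gamma_i)$ is regular and everywhere of rank $d$, and which has an \'etale map to some $\A^r$. We obtain a continuous map $M(\Cp)\to\Gr_\mu(\Cp)$. The embeddings $\iota$ are the points of $M(\Cp)$ whose $r$ coordinates are algebraically independent over $\Q_p$. The map $M(\Cp)\to\Cp^r$ is a local homeomorphism, and $\Cp$ has infinite transcendence degree over $\Q_p$. So both the embeddings and the $\overline\Q_p$-points are dense in $M(\Cp)$.

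The subset of $M(\Cp)$ where the Harder-Narasimhan polygon is at most $\HN(x)$ is open by \cite[Thm.~4.2]{NV}, and it contains all embeddings. Hence it contains a $\overline\Q_p$-point $y$. At classical points the two polygons agree \cite[Prop.~5.5]{NV}, so $\Newt(y)\leq\HN(x)$. The subset where the Newton polygon is at most $\HN(x)$ is open by \cite[Thm.~7.4.5]{KL}, and it contains $y$. Hence it contains an embedding $\iota$. Then $\HN(x)=\HN(\iota x)\leq\Newt(\iota x)\leq\HN(x)$.
\end{proof}

For the second part of the theorem we need a standard interpolation result.

\begin{lemma}\label{leminterp}
Let $1\leq j\leq m$. Any $N\geq1$ points of $C^m$ lie on a subvariety of pure codimension $j$ and of degree at most $(2m)^jN^{j/m}$.
\end{lemma}
\begin{proof}
Let $a=\lceil N^{1/m}\rceil$ and $D=ma$. The $N$-tuples of points that impose independent conditions on forms of degree $D$ on $\mathbb P^m$ form an open subset of $(\A^m)^N$. Over it, the $j$-tuples of forms of degree $D$ vanishing at the points form a vector bundle. The condition that these forms define a subscheme of codimension $j$ is open, and so is its image in $(\A^m)^N$. This image is non-empty. Indeed, take $N$ distinct points of the grid $\{1,\dotsc,a\}^m$ and the homogenizations of $\prod_{r=1}^a(z_i-r)^m$ for $i\leq j$. Thus a dense set of $N$-tuples lies on effective cycles of codimension $j$ and degree $D^j$ in $\mathbb P^m$. By properness of the Chow variety, all $N$-tuples do. We discard the components at infinity.
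\end{proof}

\begin{proof}[Proof of Theorem \ref{thmhn}]
Fix $\iota$ as in Lemma \ref{lememb}. The variety $Z$ is defined over the algebraic closure of a finitely generated extension of $K$, and $\iota$ extends to an embedding of that field into $\Cp$. Then $\iota Z$ has the same codimension and degree as $Z$. Further, $\iota$ induces an isomorphism of $\Z_p$-modules $T\to T_{\iota x}$ that maps $T\cap Z$ onto $T_{\iota x}\cap\iota Z$. If $T_{\iota x}\subset B_{-a}$, the image of $(T\cap Z)+p^nT$ is contained in $T_{\iota x}\cap(\iota Z+B_{n-a})$. Since $\alpha_k(\iota x)=\beta_k(x)$, assertion (1) follows from Theorem \ref{thmnewt}(1) for $\iota x$. The constant depends only on $\iota|_K$.

For (2), let the $L_i$ be as in Lemma \ref{lemflag}, and put $k_i=\codim L_i$ and $h_i=\rk T/(T\cap L_i)$. Choose $i$ with $k_{i-1}<k\leq k_i$, and let $m=k_i-k_{i-1}$ and $j=k-k_{i-1}$. Then
\[
\beta_k=h_{i-1}+\tfrac jm(h_i-h_{i-1}).
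\]
Choose a $\Z_p$-basis of $T$ adapted to the saturated submodules $T\cap L_i\subset T\cap L_{i-1}$. The linear combinations with coefficients in $\{0,\dotsc,p^n-1\}$ represent $T/p^nT$. Their image in $C^d/L_i$ is a union of $p^{nh_{i-1}}$ translates of one set of $p^{n(h_i-h_{i-1})}$ points of $L_{i-1}/L_i\cong C^m$. We apply Lemma \ref{leminterp} to this set, take the union of the corresponding translates, and pull it back to $C^d$. The result has pure codimension $k$ and degree at most $(2d)^dp^{n\beta_k}$.
\end{proof}

\begin{ex}
If the $\gamma_i$ have coordinates in $\overline\Q_p$, then $\alpha_k=\beta_k$ for all $k$, and the two theorems give the same exponents. Now let $h=5$ and $d=2$. The polygon with slopes $\frac12$ and $\frac13$ is Hodge-Newton indecomposable, so by \cite[Thm.~1.3]{Vie} its Newton stratum contains a weakly admissible point over a suitable $C$. For this point, $T\subset C^2$ has rank $5$, with $\alpha_1=2$ and $\beta_1=\frac52$. There are curves of degree $O(p^{2n})$ that come within $p^{-n}$ of every point of $T$. A curve that meets every coset of $p^nT$ must have degree at least a constant times $p^{5n/2}$.
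\end{ex}

\section{The admissible locus}

The constant in Theorem \ref{thmnewt} depends on $x$. For hypersurfaces, the upper bound for the degree can be made uniform, and this turns the asymptotic criterion into a finite one.

\begin{definition}
Let $\Lambda_x=\O_C\cdot T_x$. We denote by $\delta(x,n)$ the least degree of a hypersurface in $W^\vee$ that meets $t+p^n\Lambda_x$ for every $t\in T_x$.
\end{definition}

\begin{thm}\label{thmadm}
For all $x\in\Gr_\mu(C)$ and $n\geq0$ we have $\delta(x,n)\leq p^{(n+5)\alpha_1}$. The following are equivalent.
\begin{enumerate}
\item $x$ is admissible.
\item There is a $c>0$ with $\delta(x,n)\geq c\,p^{nh/d}$ for all $n$.
\item There is an $n$ with $\delta(x,n)>p^{(n+5)(h/d-1/d^2)}$.
\end{enumerate}
\end{thm}
\begin{proof}
By Theorem \ref{thmnewt}, (1) implies (2), and (2) clearly implies (3). If $x$ is not admissible, then $\alpha_1<h/d$ has denominator at most $d$, so $\alpha_1\leq h/d-1/d^2$. Thus the first assertion shows that (3) implies (1).

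To prove the first assertion we use the coordinates of Section \ref{secformal}. We first recall Fargues' bound $B_2\subseteq\Lambda_x$. The generic fiber of $G$ is the inverse image of $W$ under the logarithm of $\widehat{\mathbb G}_m^h$, see \cite{Far2} or the proof of \cite[Thm.~5.2.1]{SW}. Let $w\in W$ with $|\langle t,w\rangle|\leq p^{-2}$ for all $t\in T$. Then $a\mapsto\exp(aw)$ maps the closed unit disc to this generic fiber, which is the open unit polydisc, and has derivative $w$ at $0$. Hence $\|w\|\leq1$. By duality, $B_2\subseteq\Lambda_x$.

Write $\log_G\X=\sum_Ia_I\X^I$ and let $D=\lceil p^{(n+4)\alpha_1}\rceil\leq p^{(n+5)\alpha_1}$.

\emph{Claim.} There is an $I$ with $|I|\leq D$ and $\|a_I\|>p^{n+2}$.

Assume the contrary. The terms of degree $r$ of $\exp_G$ have coefficients in $\frac1{r!}\O_C$. So modulo $p$, the series $[p^{n+4}](\X)=\exp_G(p^{n+4}\log_G\X)$ has no terms of degree at most $D$. A homomorphism of formal groups over $\kappa$ with vanishing differential factors through Frobenius. Hence on $G_\kappa$, the endomorphism $[p^{n+4}]$ is a series in the $\X_i^{p^m}$ for some $m$ with $p^m>D$. We iterate it $r$ times and compose with isogenies between $H_\kappa$ and $G_\kappa$. This shows that for a fixed $a$ and all $r$, the endomorphism $[p^{(n+4)r+a}]$ of $H$ is a series in the $Y_i^{p^{mr}}$. Comparing with \eqref{eqmult} for large $r$, we get $m\leq(n+4)\theta_1$. This contradicts $p^m>D$, and proves the claim.

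Write $\exp\langle z,\log_G\X\rangle=\sum_IP_I(z)\X^I$. The linear part of the polynomial $P_I$ is $\langle z,a_I\rangle$. By the claim there is a $z\in B_{n+2}\subseteq p^n\Lambda_x$ with $\max_{|I|\leq D}|P_I(z)|>1$. The series \eqref{eqchar} is a unit of $\O_C[\![\X]\!]$. So for all $t\in T$,
\[
\max_{|I|\leq D}|P_I(t)|\leq1<\max_{|I|\leq D}|P_I(t+z)|.
\]
A general $\O_C$-linear combination $P$ of these $P_I$ satisfies $|P(t)|<|P(t+z)|$ for all $t$ in a set of representatives of $T/p^nT$. An analytic function without zeros on a closed polydisc has constant absolute value. Hence $P$ has a zero in every $t+p^n\Lambda_x$.
\end{proof}

\begin{remark}
After permuting the rows, we can represent $x$ by a matrix over $\O_C$ whose first $d$ rows form the identity matrix. Then $\Lambda_x=\O_C^d$. For a given $n$, the inequality in (3) says that no non-zero polynomial up to a given degree has a zero in each of the finitely many balls $\sum a_i\gamma_i+B_n$ with integers $0\leq a_i<p^n$. By quantifier elimination for algebraically closed valued fields, this is a finite Boolean combination of inequalities $|f|\leq|g|$, where $f$ and $g$ are polynomials over $\Z$ in the entries of the matrix. It can be computed from $p$, $h$, $d$ and $n$, and it does not depend on $C$. The admissible locus is the union of these sets.
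\end{remark}

We now pass from the trivial bundle to other semi-stable bundles, by the duality used in \cite[Thm.~E]{SW}. Let $\mathbb X$ be an isoclinic $p$-divisible group over $\overline{\mathbb F}_p$ of dimension $d$ and height $h$, with rational covariant Dieudonn\'e module $M$. The target of the Rapoport-Zink period map is the Grassmannian of $d$-dimensional quotients $y:M_C\to W_y$. To such a point we attach the $\Z_p$-module
\[
T(y)=\{y\circ a\mid a\in\End(\mathbb X)\}\subset\Hom(M_C,W_y)\cong C^{dh}.
\]

\begin{cor}\label{corrz}
The point $y$ lies in the image of the period map if and only if there is a $c>0$ such that for all $n$, every hypersurface in $C^{dh}$ that comes within $p^{-n}$ of all points of $T(y)$ has degree at least $c\,p^{nh/d}$.
\end{cor}
\begin{proof}
Let $\E=\E(\mathbb X)$ and $\F=\ker(\E\to i_*W_y)$. By \cite[Thm.~C]{SW}, $y$ is in the image if and only if $\F$ is trivial. As $\deg\F=0$, this means that $\F$ is semi-stable. Since $\E$ is semi-stable, $\E^\vee\otimes\E=\End(\mathbb X)\otimes\O$ is trivial of rank $h^2$. We obtain an exact sequence
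\[
0\longrightarrow\E^\vee\otimes\F\longrightarrow\End(\mathbb X)\otimes\O\longrightarrow i_*\Hom(M_C,W_y)\longrightarrow0.
\]
By \eqref{eqdual} there is a point $x$ of the Grassmannian for $(h^2,dh)$ with $T_x=T(y)$ and $\E_x\cong\E\otimes\F^\vee$. This bundle is semi-stable if and only if $\F$ is. We conclude by Theorem \ref{thmadm}.
\end{proof}

\begin{remark}
The same proof shows that Theorem \ref{thmnewt} for $T(y)$ determines all slopes of $\F$, and that the finite criterion of Theorem \ref{thmadm}(3) applies with $(h^2,dh)$ in place of $(h,d)$.
\end{remark}

\section{A Schwarz lemma}

For a function $f$ that is analytic on the closed polydisc of radius $r$ in $C^d$, let $|f|_r$ be its Gauss norm. If $f\neq0$ is analytic on $B_0$, we denote by $\bar f\in\kappa[z_1,\dotsc,z_d]$ the reduction of a multiple of $f$ of norm $1$.

\begin{thm}\label{thmschwarz}
Assume that $T=T_x\subset B_0$. There is a $c>0$ such that every non-zero analytic function $f$ on $B_0$ that has a zero in $t+B_n$ for all $t\in T$ satisfies $\deg\bar f\geq c\,p^{n\alpha_1}$. If $f$ is analytic on the polydisc of radius $R$, then
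\[
|f|_r\leq(r/R)^{c\,p^{n\alpha_1}}|f|_R\qquad\text{for }1\leq r\leq R.
\]
Neither assertion holds with a larger exponent in place of $\alpha_1$.
\end{thm}
\begin{proof}
Choose $a\geq0$ with $B_a\subseteq\Lambda_x$, and put $b=4(h+a)$.

\emph{Claim.} If $P\neq0$ is a polynomial of degree at most $D$, then $|P(t)|\geq p^{-bD/2}|P|_1$ on a subset of $T$ of volume at least $\frac12$.

For $w\in C$ we have $\int_{\Z_p}\log_p|s-w|\,ds\geq\log_p\max(1,|w|)-1$. Hence $\int_{\Z_p}\log_p|Q|\geq\log_p|Q|_1-D$ for a non-zero polynomial $Q$ in one variable of degree at most $D$. We apply this to the variables of $Q(s)=P(\sum s_i\gamma_i)$ one at a time, passing at each step to a coefficient of largest Gauss norm. Since $|Q|_1=\sup_{\Lambda_x}|P|\geq p^{-aD}|P|_1$, we obtain
\[
\int_T\log_p\frac{|P|_1}{|P(t)|}\,dt\leq(h+a)D.
\]
The integrand is non-negative, so the claim follows.

Let $|f|_1=1$ and $\delta=\deg\bar f$. As $f$ has a zero, $\delta\geq1$, and so we may assume that $n\geq b$. Put $g(z)=f(p^bz)$, and let $P$ be the sum of the terms of $g$ of degree at most $2\delta$. Then $|P|_1\geq p^{-b\delta}$ and $|g-P|_1<p^{-2b\delta}$. By the claim, $|P(t)|\geq p^{-2b\delta}$ for $t$ in a set of volume at least $\frac12$. For such $t$, the function $g$ has a zero in $t+B_{n-b}$, because $p^bt\in T$. At this zero, $|P|<|P(t)|$. So $P$ also has a zero in $t+B_{n-b}$. Theorem \ref{thmnewt}(1) for the hypersurface $P=0$ now gives $\frac12\leq2c'\delta\,p^{-(n-b)\alpha_1}$ for a constant $c'$, which is the first assertion.

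The second assertion follows because $\log|f|_r$ is a convex function of $\log r$ whose right derivative at $r=1$ is $\delta$. Optimality is shown by the equations of the hypersurfaces in Theorem \ref{thmnewt}(2).
\end{proof}

\begin{cor}
Let $\gamma_1,\dotsc,\gamma_h\in\overline\Z_p^{\,d}$ span $\Cp^d$, let $T=\sum\Z_p\gamma_i$, and let $\beta$ be the minimum of $\rk T/(T\cap L)$ divided by $\codim L$ over all proper subspaces $L$. There is a $c>0$ such that for all $N\geq1$, every non-zero analytic function $f$ on $B_0$ that vanishes at all $\sum a_i\gamma_i$ with integers $0\leq a_i<N$ satisfies $\deg\bar f\geq cN^\beta$.
\end{cor}
\begin{proof}
The corresponding point $x$ is classical, so $\alpha_1=\beta_1=\beta$ by \cite[Prop.~5.5]{NV} and Lemma \ref{lemflag}. We apply the theorem with $n=\lfloor\log_pN\rfloor$.
\end{proof}

\appendix
\section{Functions on affinoid curves}

We prove the three lemmas used in Proposition \ref{propcut}. Let $\Y$ be a smooth connected affinoid curve over $C$. We equip $A=\O(\Y)$ with the supremum norm, and denote its unit ball by $A^\circ$.

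\begin{lemma}\label{lemexp}
Let $u$ be a finite morphism from $\Y$ to the closed disc of radius $\eta\in|C^\times|$. The set of $a\in C$ for which $dE=aE\,du$ has a non-zero solution $E\in A$ is contained in a finite union of closed discs of radius $1/\eta$. In particular, it contains no disc of larger radius.
\end{lemma}
\begin{proof}
Let $K$ be the fraction field of the ring of functions on the disc, with its multiplicative Gauss norm. For $f\in K^\times$ we have $|f'/f|\leq1/\eta$. The fraction field $K'$ of $A$ is finite over $K$, and $d/du$ extends to it. Let $E_1,\dotsc,E_r$ be non-zero solutions for values $a_1,\dotsc,a_r$ whose mutual distances exceed $1/\eta$. It is enough to show that they are linearly independent over $K$, since then $r\leq[K':K]$. Otherwise take a shortest relation $\sum f_iE_i=0$, say with $f_1=1$ and $f_2\neq0$. Applying $d/du-a_1$ gives a shorter relation, whose coefficients must vanish. Thus $a_1-a_2=f_2'/f_2$, a contradiction. The last assertion holds because $\kappa$ is infinite.
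\end{proof}

\begin{lemma}\label{lemvalues}
Assume that $P\in A$ takes a value in $\O_C$ and a value outside $\O_C$. Then $P(\Y)$ contains all but finitely many residue classes of $\O_C$.
\end{lemma}
\begin{proof}
Let $\Y'$ be the non-empty affinoid subdomain defined by $|P|\leq1$. Assume that $P(\Y')$ lies in the residue classes of $a_1,\dotsc,a_r\in\O_C$, and let $g=\prod(P-a_i)$. By the maximum principle there is an $\varepsilon<1$ with $|g|\leq\varepsilon$ on $\Y'$, while $|g|>1$ outside $\Y'$. Then $\Y$ is the disjoint union of the non-empty affinoids $\{|g|\leq\varepsilon\}$ and $\{|g|\geq1\}$, which contradicts its connectedness.

So the map from the reduction of $\Y'$, an affine curve over $\kappa$, to $\A^1_\kappa$ has infinite image. It is finite over some non-empty open subset of $\A^1_\kappa$. Let $\mathcal U$ be the preimage of this subset in the closed unit disc. By \cite[6.3.5, Thm.~1]{BGR}, the map $P^{-1}(\mathcal U)\to\mathcal U$ is finite. Its image is Zariski closed and infinite, and hence equal to $\mathcal U$.
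\end{proof}

The last lemma is a truncated form of Dwork's integrality criterion \cite{Dwo}. Let $U=(U_1,\dotsc,U_e)$, let $q>1$ be a power of $p$, and let $\psi=(\psi_1,\dotsc,\psi_e)$ be polynomials in $\O_C[U]$ without terms of degree less than $q$.

\begin{lemma}\label{lemdwork}
Let $f\in A[\![U]\!]$ be a series without constant term such that $f\circ\psi-qf\in pA^\circ[\![U]\!]$. Assume that the coefficients of $\exp f$ in degrees at most $D$ lie in $A^\circ$. Let $s>0$ with $Ds\geq v(q)+2$. Then for every $w\in C^e$ with $v(w_i)\geq s$ for all $i$, the series $f$ converges at $w$, and $f(w)=\log E$ for some $E\in A$ with $\|E-1\|<1$.
\end{lemma}
\begin{proof}
Let $Q\in A^\circ[U]$ be the sum of the terms of $\exp f$ of degree at most $D$. It has constant term $1$, so it is a unit of $A^\circ[\![U]\!]$. The series $R=f-\log Q$ has only terms of degree greater than $D$. Since $p^r/r!\in\Z_p$ for all $r$, we have
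\[
\exp(R\circ\psi-qR)=\exp(f\circ\psi-qf)\cdot\frac{Q^q}{Q\circ\psi}=1+g,
\]
where $g\in A^\circ[\![U]\!]$ has only terms of degree greater than $D$. Iterating the resulting equation $qR=R\circ\psi-\log(1+g)$, we obtain the formal identity
\[
R=-\sum_{r\geq0}q^{-r-1}\log(1+g\circ\psi^r).
\]
The series $g\circ\psi^r$ is integral and has only terms of degree greater than $Dq^r$. For the Gauss norm of radius $p^{-s}$, the $r$-th summand therefore has valuation at least $Dsq^r-(r+1)v(q)\geq2(r+1)$. So $R$ converges on the polydisc of this radius and has norm at most $p^{-2}$. On the same polydisc $Q-1$ has norm at most $p^{-s}<1$, so $\log Q$ converges as well. We take $E=Q(w)\exp R(w)$.
\end{proof}

\begin{thebibliography}{GHH25}

\bibitem[BGR84]{BGR} S.~Bosch, U.~G\"untzer and R.~Remmert. \emph{Non-Archimedean analysis}. Grundlehren Math. Wiss. 261, Springer, 1984.

\bibitem[CF00]{CF} P.~Colmez and J.-M.~Fontaine. Construction des repr\'esentations $p$-adiques semi-stables. \emph{Invent. Math.} 140, 2000.

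\bibitem[DOR10]{DOR} J.-F.~Dat, S.~Orlik and M.~Rapoport. \emph{Period domains over finite and $p$-adic fields}. Cambridge Tracts in Math. 183, 2010.

\bibitem[Dwo58]{Dwo} B.~Dwork. Norm residue symbol in local number fields. \emph{Abh. Math. Sem. Univ. Hamburg} 22, 1958.

\bibitem[Fal10]{Fal} G.~Faltings. Coverings of $p$-adic period domains. \emph{J. Reine Angew. Math.} 643, 2010.

\bibitem[Far]{Far} L.~Fargues. Th\'eorie de la r\'eduction pour les groupes $p$-divisibles. Preprint.

\bibitem[Far19]{Far2} L.~Fargues. Groupes analytiques rigides $p$-divisibles. \emph{Math. Ann.} 374, 2019.

\bibitem[FF18]{FF} L.~Fargues and J.-M.~Fontaine. \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}. Ast\'erisque 406, 2018.

\bibitem[GHH25]{GHH} A.~Graham, P.~van Hoften and S.~Howe. $p$-adic Fourier theory in families. arXiv:2507.05374.

\bibitem[Gro71]{Gro} A.~Grothendieck. Groupes de Barsotti-Tate et cristaux. \emph{Actes du Congr\`es International des Math\'ematiciens (Nice, 1970)}, Tome 1, 1971.

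\bibitem[Har08]{Har} U.~Hartl. On period spaces for $p$-divisible groups. \emph{C. R. Math. Acad. Sci. Paris} 346, 2008.

\bibitem[HL26]{HL} S.~Howe and R.~Li. $\Q_p$-analytic intersections of $\Cp$-analytic manifolds with perfectoid Banach-Colmez spaces. arXiv:2611.31104.

\bibitem[Kat77]{Kat} N.~Katz. Formal groups and $p$-adic interpolation. \emph{Ast\'erisque} 41--42, 1977.

\bibitem[KL15]{KL} K.~Kedlaya and R.~Liu. \emph{Relative $p$-adic Hodge theory: foundations}. Ast\'erisque 371, 2015.

\bibitem[NV21]{NV} K.~H.~Nguyen and E.~Viehmann. A Harder-Narasimhan stratification of the $B^+_{\rm dR}$-Grassmannian. Preprint, 2021; \emph{Compos. Math.} 159, 2023.

\bibitem[Oes82]{Oes} J.~Oesterl\'e. R\'eduction modulo $p^n$ des sous-ensembles analytiques ferm\'es de $\Z_p^N$. \emph{Invent. Math.} 66, 1982.

\bibitem[Phi86]{Phi} P.~Philippon. Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs. \emph{Bull. Soc. Math. France} 114, 1986.

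\bibitem[RZ96]{RZ} M.~Rapoport and Th.~Zink. \emph{Period spaces for $p$-divisible groups}. Ann. of Math. Studies 141, 1996.

\bibitem[Rob78]{Rob} P.~Robba. Lemmes de Schwarz et lemmes d'approximations $p$-adiques en plusieurs variables. \emph{Invent. Math.} 48, 1978.

\bibitem[Roy02]{Roy} D.~Roy. Interpolation sur des perturbations d'ensembles produits. \emph{Bull. Soc. Math. France} 130, 2002.

\bibitem[ST01]{ST} P.~Schneider and J.~Teitelbaum. $p$-adic Fourier theory. \emph{Doc. Math.} 6, 2001.

\bibitem[SW13]{SW} P.~Scholze and J.~Weinstein. Moduli of $p$-divisible groups. \emph{Camb. J. Math.} 1, 2013.

\bibitem[SW20]{SW2} P.~Scholze and J.~Weinstein. \emph{Berkeley lectures on $p$-adic geometry}. Ann. of Math. Studies 207, 2020.

\bibitem[Ser66]{Ser} J.-P.~Serre. D\'ependance d'exponentielles $p$-adiques. \emph{S\'eminaire Delange-Pisot-Poitou} 7, 1965--66.

\bibitem[Vie21]{Vie} E.~Viehmann. On Newton strata in the $B^+_{\rm dR}$-Grassmannian. Preprint, 2021; \emph{Duke Math. J.} 173, 2024.

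\bibitem[Wal79]{Wal} M.~Waldschmidt. \emph{Nombres transcendants et groupes alg\'ebriques}. Ast\'erisque 69--70, 1979.

\bibitem[Won93]{Won} R.~Wongkew. Volumes of tubular neighbourhoods of real algebraic varieties. \emph{Pacific J. Math.} 159, 1993.

\end{thebibliography}
\end{document}
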